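\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\vPi}{\vec{\Pi}}
\newcommand{\vT}{\vec{T}}

\title{Linear response, variance reduction and the Einstein relation for underdamped Langevin fluids, uniformly in the number of particles}
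\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the non-equilibrium computation of transport coefficients for a fluid of $N$ interacting particles following underdamped Langevin dynamics, when a forcing of size $\eta$ acts on or around a tagged particle. Mass is conserved, so there is no spectral gap uniform in $N$, and the noise is degenerate. We work in dimension $d\geq 3$, with finite range, possibly non-convex interactions of bounded insertion energy, at low density or high temperature. We prove that the steady state response of local observables is linear up to an error $C|\eta|^{1+a}$, where $C$ and $a>0$ do not depend on $N$ or on the volume. As a consequence, the Einstein relation between mobility and self-diffusion holds when the thermodynamic limit is taken before the limit of small forcing. We also bound the mean square error of the standard estimator uniformly in $N$, and construct a local control variate which lowers the statistical term in this bound from $1/(\eta^2t)$ to $|\eta|^{2a}/(\eta^2t)$.
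\end{abstract}

\section{Introduction}

Molecular dynamics infers macroscopic properties of matter from the trajectories of a large but finite number $N$ of particles. Transport coefficients are among the hardest of these properties to compute. In the non-equilibrium method, one applies a forcing of size $\eta$, measures the average response of an observable, and divides by $\eta$; see \cite{LS,Review} for reviews. Two limits are therefore involved, $\eta\to0$ and $N\to\infty$. The method rests on the belief that a forcing which is small enough for one system remains small enough for a much larger one.

The basic example is the mobility. A tagged particle pulled through a fluid by a force $\eta$ acquires a mean velocity $v(\eta)$. At unit temperature, the Einstein relation states that
\begin{equation}\label{eq:intro}
\lim_{\eta\to0}\frac{v(\eta)}{\eta}=D,
\end{equation}
where $D$ is the self-diffusion coefficient at equilibrium. In a fixed finite system this is classical \cite{Rodenhausen,LS}. The physically relevant statement is the one in which $N\to\infty$ first.

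The numerical analysis of non-equilibrium estimators is usually carried out at fixed $N$. For elliptic diffusions which are contractive at infinity, Darshan, Eberle and Stoltz \cite{DES} quantify the bias and the variance of the standard estimator, and reduce the variance from order $\eta^{-2}$ to order $\eta^{-1}$ by a sticky coupling. They leave open the behavior in large dimension and the case of kinetic Langevin dynamics. For a fluid, the first question meets a structural obstacle. The constants in such an analysis come from geometric ergodicity, whereas a density fluctuation in a box of side $L$ needs a time of order $L^2$ to relax. Perturbation theory around the spectral gap thus controls only a range of forcings that shrinks as the system grows.

In this article we address both questions for forcings localized around a tagged particle. We prove a linear response expansion with a remainder uniform in $N$ (Theorem~\ref{thm:response}), error bounds and a variance reduction uniform in $N$ (Theorem~\ref{thm:estimators}), and the relation \eqref{eq:intro} with a uniform algebraic rate (Theorem~\ref{thm:einstein}). The variance reduction does not use a coupling. It uses an approximate solution of a Poisson equation, as in \cite{AC,RS}. The main step is to show that there is such a solution which depends only on the particles near the tagged one, and whose accuracy does not depend on $N$.

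There is a long line of work on \eqref{eq:intro} in infinite systems. The diffusive behavior of a tagged particle among overdamped Brownian particles at equilibrium is established in \cite{GP,CFG}. Lebowitz and Rost \cite{LR} prove an Einstein relation on the time scale $\eta^{-2}$, on which the forced and equilibrium path measures remain comparable. For times much longer than $\eta^{-2}$, the relation was proved for environments with a spectral gap \cite{KO}, for static environments with finite range dependence \cite{GMP}, and by Loulakis \cite{Loulakis} for the symmetric exclusion process in $d\geq3$. We know of no earlier result of this kind for interacting particles with inertia.

Two groups of works are closest to our proof. As in \cite{Loulakis}, transience enters through an inequality that bounds local observables by a Dirichlet form. Here it is a Hardy inequality for the canonical Gibbs measure. Localization by averaged conditional expectations goes back to \cite{Varadhan,JLQY}. It was brought to the continuum in \cite{Gu} and used for quantitative homogenization in \cite{GGM,GMN}, for reversible elliptic dynamics with a Poisson invariant measure. We combine this localization with hypocoercive estimates \cite{Herau,Villani}. This is possible because the errors due to localization lie in the position directions, and the Hamiltonian part of the generator pairs them with momentum derivatives, which the noise controls.

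\paragraph{Outline.} In Section~\ref{sec:setting} we define the dynamics and the estimators and state the main results. Section~\ref{sec:equilibrium} gathers estimates on the equilibrium dynamics. In Section~\ref{sec:local} we construct local approximate solutions of the Poisson equation. We prove the main results in Section~\ref{sec:proofs} and discuss their limitations in Section~\ref{sec:perspectives}. The proofs of the Hardy inequality and of the localization lemma are deferred to Appendices~\ref{app:hardy} and~\ref{app:loc}.

\section{Linear Response and Transport Coefficients}\label{sec:setting}

\subsection{Definition of the Dynamics}

Let $d\geq3$, $L\geq4$ and $\T=(\R/L\mathbb{Z})^d$. We consider particles labelled $0,\dots,N$, the tagged particle being $0$. Particle $j$ has state $z_j=(x_j,p_j)\in\T\times\R^d$, and we write $z=(x,p)$ for the state of the system. The mass and the temperature are set to one. For a friction $\gamma>0$, the dynamics is
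\begin{equation}\label{eq:sde}
dx_t=p_t\,dt,\qquad dp_t=\big(-\nabla H(x_t)+\eta F(x_t)-\gamma p_t\big)\,dt+\sqrt{2\gamma}\,dW_t .
\end{equation}
The potential energy $H(\omega)$ is defined for every finite configuration $\omega$ of positions. It is smooth, symmetric and translation invariant. We denote by $U(y|\omega)=H(\omega,y)-H(\omega)$ the energy needed to insert a particle at $y$. The norm $|\cdot|$ of a vector indexed by the particles is the Euclidean norm, summed over all particles.

\begin{assumption}\label{ass:H}
The insertion energy $U(y|\omega)$ depends only on the particles of $\omega$ at distance less than $1$ from $y$. There are $U_\star,K>0$ such that $|U|\leq U_\star$ and $|\nabla^2H\,\xi|\leq K|\xi|$ for all $\xi$, whatever the number of particles.
\end{assumption}

\begin{assumption}\label{ass:density}
The density $\rho=N/L^d$ satisfies $\rho\,(e^{4U_\star}-1)\leq c_d$, where $c_d>0$ is a constant depending only on $d$, fixed in Appendix~\ref{app:hardy}.
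\end{assumption}

Since energies are measured in units of the temperature, Assumption~\ref{ass:density} holds at low density for any temperature, and at high temperature for any density. A bounded function with bounded Hessian has a bounded gradient. Hence the full gradient of $U$ with respect to $(y,\omega)$ is bounded in terms of $U_\star$ and $K$, and so is the force on any one particle.

\begin{remark}
Assumption~\ref{ass:H} covers every smooth finite range pair potential $\mathsf v$, convex or not, once the interaction is switched off in overcrowded regions. Choose the unit of length so that $\mathsf v$ is supported in the ball of radius $1/8$, and let $k$ be a smooth probability density supported in that ball. Let $m\geq0$ be smooth, equal to $1$ for $|y|\leq1/4$ and to $0$ for $|y|\geq1/2$. Let $\theta$ be smooth, equal to $1$ on $[0,M]$ and to $0$ on $[M+1,\infty)$. Set
\[
H(x)=\frac12\int_\T\theta\Big(\sum_lm(y-x_l)\Big)\sum_{i\neq j}k(y-x_i)\,\mathsf v(x_i-x_j)\,dy .
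\]
This is the usual pair energy whenever no ball of radius $1/2$ holds more than $M$ particles. At most $M+1$ particles contribute to the pair sum where the integrand is nonzero, and $|\nabla m|^2\leq Cm$. So Assumption~\ref{ass:H} holds with constants depending on $\mathsf v$ and $M$. Uncapped pair potentials are not covered.
\end{remark}

For $\eta=0$, the Gibbs measure $\nu\propto e^{-H(x)-|p|^2/2}dx\,dp$ is invariant. For $r>0$, let $\cF_r$ be the $\sigma$-algebra generated by $z_0$ and by the labels and states of the particles at distance less than $r$ from $x_0$.

\begin{assumption}\label{ass:local}
The forcing $F$ and the observable $\varphi$ are smooth with bounded derivatives, translation invariant and $\cF_2$-measurable. Moreover $|F|\leq1$, $|\varphi|+|\nabla\varphi|\leq1$ and $\nu(\varphi)=0$.
\end{assumption}

The forcing need not be a gradient. For fixed $N$, the dynamics \eqref{eq:sde} has a unique invariant probability measure $\nu_\eta$, and time averages of bounded functions converge almost surely to their averages under $\nu_\eta$; see \cite{LS}. This qualitative fact is the only ergodic property we use. We write $\E_\eta$ for the expectation under \eqref{eq:sde} started from $\nu$.

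\subsection{Estimators of Linear Response}

The transport coefficient and its standard estimator are
\[
\alpha=\lim_{\eta\to0}\frac{\nu_\eta(\varphi)}{\eta},\qquad\widehat\Phi_{\eta,t}=\frac1{\eta t}\int_0^t\varphi(z_s)\,ds .
\]
Given a Lipschitz function $g$, we also consider the estimator with a martingale control variate,
\[
\widehat\Psi^g_{\eta,t}=\widehat\Phi_{\eta,t}-\frac{M^g_t}{\eta t},\qquad M_t^g=\sqrt{2\gamma}\int_0^t\nabla_pg(z_s)\cdot dW_s .
\]
The two estimators have the same mean for every $g$.

\subsection{Quantitative Results}

Assumptions~\ref{ass:H}--\ref{ass:local} are in force throughout. The letters $C$, $c$ and $a$ denote positive constants which depend only on $d,\gamma,U_\star,K$. In particular, \emph{they do not depend on $N$ or $L$}. The values of $C$ and $c$ may change from line to line.

\begin{theorem}\label{thm:response}
The limit $\alpha$ exists, $|\alpha|\leq C$, and
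\[
\forall\eta\in[-1,1],\qquad|\nu_\eta(\varphi)-\eta\alpha|\leq C|\eta|^{1+a}.
\]
\end{theorem}

\begin{theorem}\label{thm:estimators}
Let $0<|\eta|\leq1$. There is an $\cF_r$-measurable Lipschitz function $g$, with $r\leq C|\eta|^{-1/(2d+18)}$, such that for all $t\geq1/|\eta|$,
\[
\E_\eta\big|\widehat\Phi_{\eta,t}-\alpha\big|^2\leq C\Big(|\eta|^{2a}+\frac1{\eta^2t}\Big),\qquad
\E_\eta\big|\widehat\Psi^g_{\eta,t}-\alpha\big|^2\leq C\Big(|\eta|^{2a}+\frac{|\eta|^{2a}}{\eta^2t}\Big).
\]
\end{theorem}

Now let $F$ be the constant force equal to a unit vector $e\in\R^d$ on the tagged particle and to $0$ on the others. Denote by $X_t=\int_0^te\cdot p_{0,s}\,ds$ the displacement of the tagged particle and by $v(\eta)=\nu_\eta(e\cdot p_0)$ its steady velocity.

\begin{theorem}[Einstein relation]\label{thm:einstein}
The self-diffusion coefficient $D=\lim_{t\to\infty}\E_0[X_t^2]/(2t)$ exists and satisfies $c\leq D\leq C$. For $t\geq1$ and $0<|\eta|\leq1$,
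\[
\Big|\frac{\E_0[X_t^2]}{2t}-D\Big|\leq Ct^{-a},\qquad\Big|\frac{v(\eta)}\eta-D\Big|\leq C|\eta|^a .
\]
If in addition $t\geq1/|\eta|$, then
\[
\E_\eta\Big|\frac{X_t}{\eta t}-D\Big|^2\leq C\Big(|\eta|^{2a}+\frac1{\eta^2t}\Big).
\]
\end{theorem}

Consider any sequence of systems with $L\to\infty$ along which the equilibrium mean square displacement converges at each fixed time to some $\sigma^2(t)$. The first bound shows that $D$ converges to $D_\infty=\lim_{t\to\infty}\sigma^2(t)/(2t)>0$. The other two show that the measured mobility converges to $D_\infty$ when $\eta\to0$ is taken last, whether $t\to\infty$ is taken before or after $N\to\infty$.

\section{Properties of the Equilibrium Dynamics}\label{sec:equilibrium}

\paragraph{Notation.} We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\nu)$. Unless stated otherwise, functions are translation invariant. Let $\mathscr S$ be the space of smooth functions which are bounded together with all their derivatives. It is stable under the equilibrium semigroup $P_t$, with bounds that may depend on $N$ and are locally uniform in $t$.

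Let $\Pi_r$ be the conditional expectation given $\cF_r$ under $\nu$, and let $n_r$ be the number of untagged particles at distance less than $r$ from $x_0$. For a vector field $\xi=(\xi_j)_{0\leq j\leq N}$, set $(\vPi_r\xi)_j=\one_{\{|x_j-x_0|<r\}}\Pi_r\xi_j$. The operators $\Pi_r$ and $\vPi_r$ are orthogonal projections, increasing in $r$. A number is dyadic if it belongs to $\{1,2,4,\dots\}$.

With $\nabla_p^*\zeta=p\cdot\zeta-\mathrm{div}_p\zeta$, the equilibrium generator is $\cL=p\cdot\nabla_x-\nabla H\cdot\nabla_p-\gamma\nabla_p^*\nabla_p$. Integration by parts gives
\begin{equation}\label{eq:form}
\langle\cL\phi,\psi\rangle=-\cB(\nabla\phi,\nabla\psi),\qquad
\cB(\xi,\xi')=\gamma\langle\xi_p,\xi_p'\rangle+\langle\xi_p,\xi_x'\rangle-\langle\xi_x,\xi_p'\rangle .
\end{equation}
We call a bounded function \emph{$p$-smooth} if it has bounded derivatives of all orders in $p$. If $g$ is Lipschitz and $p$-smooth, mollifying in $x$ approximates $g$, $\nabla g$ and $\cL g$ in $L^2(\nu)$. Hence \eqref{eq:form} and It\^o's formula apply to $g$.

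\subsection{A Hardy Inequality}

The following inequality replaces the spectral gap. It is the only place where we use $d\geq3$, and it is proved in Appendix~\ref{app:hardy}.

\begin{proposition}\label{prop:hardy}
Let $h\in\mathscr S$ with $\inf h>0$ and $\|h\|=1$, and set $h_r=(\Pi_rh^2)^{1/2}$. Then
\[
\sum_{r\leq L/4\text{ dyadic}}r^{-2}\|h_r-1\|^2+L^{-2}\|h-1\|^2\leq C\|\nabla h\|^2 .
\]
\end{proposition}

By Jensen's inequality, $\|h_r-1\|^2=2-2\nu(h_r)$ is nondecreasing in $r$ and bounded by $\|h-1\|^2$. Therefore
\begin{equation}\label{eq:hardy1}
\forall r\geq1,\qquad\|h_r-1\|\leq Cr\|\nabla h\| .
\end{equation}
Take $h=\sqrt{1+s\psi}$ and let $s\to0$. We obtain, for $\psi\in\mathscr S$ with mean zero, and then by approximation for every bounded Lipschitz $\psi$ with mean zero,
\begin{equation}\label{eq:hardy2}
\sum_{r\leq L/4\text{ dyadic}}r^{-2}\|\Pi_r\psi\|^2\leq C\|\nabla\psi\|^2,\qquad\|\Pi_r\psi\|\leq Cr\|\nabla\psi\|\quad(r\geq1).
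\end{equation}

\subsection{Hypocoercive Estimates}

We use the twisted gradients of \cite{Herau,Villani}. We have $\nabla\cL\psi=\cL\nabla\psi+\sA\nabla\psi$, where $\sA\xi=(-\nabla^2H\,\xi_p,\ \xi_x-\gamma\xi_p)$. For $s\in[0,1]$, let
\[
\sG_s\xi=\Big(\frac{s^3}3\xi_x-s^2\xi_p,\ -s^2\xi_x+4s\xi_p\Big),\qquad\sG=\sG_1 .
\]
These matrices are symmetric, and positive definite for $s>0$. One computes
\[
\sG_s\xi\cdot\sA\xi\leq-s^2|\xi_x|^2+C\big(s|\xi_x||\xi_p|+|\xi_p|^2\big),\qquad
\partial_s\sG_s\xi\cdot\xi=s^2|\xi_x|^2-4s\,\xi_x\cdot\xi_p+4|\xi_p|^2 .
\]
Hence there is a constant $\Lambda\leq C$ such that
\begin{equation}\label{eq:twist}
\partial_s\sG_s\xi\cdot\xi+2\sG_s\xi\cdot\sA\xi\leq\gamma\Lambda|\xi_p|^2,\qquad2\sG\xi\cdot\sA\xi\leq-|\xi|^2+\gamma\Lambda|\xi_p|^2 .
\end{equation}

\begin{lemma}\label{lem:hypo}
For $\psi\in\mathscr S$,
\begin{equation}\label{eq:reverse}
\|\nabla P_1\psi\|^2\leq C\big(\|\psi\|^2-\|P_1\psi\|^2\big).
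\end{equation}
Moreover, $w_t=\int_0^tP_s\varphi\,ds$ satisfies
\begin{equation}\label{eq:w}
\|w_t\|_\infty+\|\nabla w_t\|_\infty\leq Ct,\qquad\|w_t\|^2+\int_0^t\big(\|\nabla w_s\|^2+\|\nabla_p\nabla w_s\|^2\big)ds\leq Ct .
\end{equation}
\end{lemma}

\begin{proof}
By the first inequality in \eqref{eq:twist}, $\Lambda\|P_s\psi\|^2+\langle\sG_s\nabla P_s\psi,\nabla P_s\psi\rangle$ is nonincreasing on $[0,1]$. This gives \eqref{eq:reverse}.

Set $Q(\psi)=\Lambda\psi^2+\sG\nabla\psi\cdot\nabla\psi$. If $\partial_t\psi=\cL\psi+f$, the second inequality in \eqref{eq:twist} gives
\[
(\partial_t-\cL)Q(\psi)\leq-|\nabla\psi|^2-c|\nabla_p\nabla\psi|^2+2\Lambda\psi f+2\sG\nabla\psi\cdot\nabla f .
\]
With $\psi=P_t\varphi$ and $f=0$ we get $Q(P_t\varphi)\leq P_tQ(\varphi)\leq C$, which yields the uniform bounds. Next take $\psi=w_t$ and $f=\varphi$, and integrate against $\nu$. By \eqref{eq:hardy2}, $|\langle\varphi,w_t\rangle|=|\langle\varphi,\Pi_2w_t\rangle|\leq C\|\nabla w_t\|$. Thus
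\[
\frac d{dt}\nu\big(Q(w_t)\big)\leq-\frac12\|\nabla w_t\|^2-c\|\nabla_p\nabla w_t\|^2+C ,
\]
and we conclude by integrating in time from $w_0=0$.
\end{proof}

\subsection{Concentration of Time Averages}

Bounding exponential moments by operator norms is a standard method \cite{Lezaud}. It usually relies on a spectral gap, which we replace by \eqref{eq:hardy1} and \eqref{eq:reverse}.

\begin{lemma}\label{lem:bernstein}
Let $r,t\geq1$ and let $V$ be $\cF_r$-measurable with $r^2\|V\|_\infty\leq c$. Then
\begin{equation}\label{eq:bernstein}
\log\E_0\exp\int_0^tV(z_s)\,ds\leq
\begin{cases}Ctr^2\|V\|^2&\text{if }\nu(V)=0,\\ Ct\,\nu(V)&\text{if }V\geq0.\end{cases}
\end{equation}
For every $p$-smooth vector field $\zeta$,
\begin{equation}\label{eq:LZ}
\E_0\exp\int_0^t\Big(\nabla_p^*\zeta-\frac{|\zeta|^2}\gamma\Big)(z_s)\,ds\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\nu(V)=0$. The function $V'=e^{2V}-1$ satisfies $|V'|\leq C|V|$ and $\nu(V')\leq C\|V\|^2$. For $h$ as in Proposition~\ref{prop:hardy},
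\[
\nu(V'h^2)=\nu(V')+2\langle V',h_r-1\rangle+\langle V',(h_r-1)^2\rangle .
\]
Let $\psi\in\mathscr S$ with $\inf\psi>0$ and $\|\psi\|=1$. We apply this identity and \eqref{eq:hardy1} to $P_1\psi/\|P_1\psi\|$ and obtain
\[
\|e^VP_1\psi\|^2\leq\|P_1\psi\|^2+C\|V\|^2+Cr\|V\|\,\|\nabla P_1\psi\|+Cr^2\|V\|_\infty\|\nabla P_1\psi\|^2 .
\]
By \eqref{eq:reverse}, $\|P_1\psi\|^2\leq1-c\|\nabla P_1\psi\|^2$. So if $r^2\|V\|_\infty$ is small enough, the right hand side is at most $1+Cr^2\|V\|^2$. Since $e^VP_1$ preserves positivity, this bounds its squared operator norm. By stationarity and the Markov property,
\[
\E_0\exp\sum_{k=0}^{n-1}V(z_{s+k})=\big\langle1,(e^VP_1)^n1\big\rangle\leq e^{Cnr^2\|V\|^2}.
\]
Averaging over $s\in[0,1]$ with Jensen's inequality gives the first case of \eqref{eq:bernstein}. For the second, apply the first to $V-\nu(V)$ and use $r^2\|V\|^2\leq c\,\nu(V)$.

For \eqref{eq:LZ} we use the forward--backward decomposition of \cite{LZ}. By mollification and Fatou's lemma, we may assume that $\zeta$ is smooth. In terms of a Stratonovich integral,
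\[
M:=\sqrt{2\gamma}\int_0^t\zeta\cdot dW=\int_0^t\zeta\circ dp+\int_0^t\big(\zeta\cdot\nabla H+\gamma\nabla_p^*\zeta\big)ds .
\]
The time reversed stationary process solves \eqref{eq:sde} with $\eta=0$ and with the signs of the Hamiltonian terms changed. The corresponding martingale $\widehat M$ is given by the same formula, with the signs of the Stratonovich integral and of $\zeta\cdot\nabla H$ changed. Hence $M+\widehat M=2\gamma\int_0^t\nabla_p^*\zeta\,ds$. The exponential in \eqref{eq:LZ} is then the geometric mean of the exponential martingales of $M/\gamma$ and $\widehat M/\gamma$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

By Girsanov's theorem, the law of the forced dynamics on $[0,t]$ has a density with respect to the equilibrium law, with second moment at most $e^{\eta^2t/(2\gamma)}$. Thus, for any functional $Y$ of the path on $[0,t]$,
\begin{equation}\label{eq:girsanov}
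\log\E_\eta e^Y\leq C\eta^2t+\tfrac12\log\E_0e^{2Y}.
\end{equation}

\begin{remark}
Let $V$ be $\cF_r$-measurable and centered, with $|V|\leq1$ and $0<r|\eta|\leq c$. Apply \eqref{eq:bernstein} and \eqref{eq:girsanov} to $|\eta|V/r$, use Jensen's inequality and let $t\to\infty$. This gives $\nu_\eta(V)\leq Cr|\eta|$. Hence $\nu_\eta$ and $\nu$ can be coupled so that the environments within distance $r$ of the tagged particle agree with probability at least $1-Cr|\eta|$. This is a local counterpart, uniform in $N$, of the estimate behind the sticky coupling of \cite{DES}.
\end{remark}

\section{Control Variates Based on Local Solutions of the Poisson Equation}\label{sec:local}

\subsection{Quantitative Result}

We solve $-\cL g=\varphi$ up to two errors, which are exactly of the two types controlled by Lemma~\ref{lem:bernstein}.

\begin{proposition}\label{prop:local}
There is $a_0\in(0,1/2]$, depending only on $d,\gamma,U_\star,K$, with the following property. For every dyadic $R\geq16$ there are a $p$-smooth Lipschitz function $g$, a centered function $V$ and a $p$-smooth vector field $\zeta$, all $\cF_{8\sqrt dR}$-measurable, such that
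\begin{equation}\label{eq:decomposition}
\varphi+\cL g=V+\nabla_p^*\zeta,
\end{equation}
with
\[
R\|V\|+\|\zeta\|\leq CR^{-a_0},\qquad\|\nabla_pg\|\leq C,\qquad\|g\|_\infty+\|\nabla_pg\|_\infty+\|V\|_\infty+\|\zeta\|_\infty\leq CR^{d+5}.
\]
\end{proposition}

\subsection{Localization}

Conditioning on the particles in a ball produces a function which jumps when a particle crosses the boundary. We therefore average over the radius. We also average over the center, so that the ball need not follow the tagged particle.

Let $16\leq R\leq L/16$. Let $\kappa$ be a smooth probability density supported in $\{|y|<R/2\}$ with $\int|\nabla\kappa|\leq C/R$. For $y\in\T$ and $r>0$, set $S=S(y,r)=\{0\}\cup\{j:|x_j-y|<r\}$. Let $E_{y,r}$ be the conditional expectation given $S$ and $(z_j)_{j\in S}$. Define
\[
T\psi=\frac1R\int_R^{2R}\!\!\int_\T\kappa(y-x_0)\,E_{y,r}\psi\,dy\,dr,\qquad
(\vT\xi)_j=\frac1R\int_R^{2R}\!\!\int_\T\kappa(y-x_0)\,\one_{\{j\in S\}}E_{y,r}\xi_j\,dy\,dr .
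\]
Given $x_0$, these are averages of orthogonal projections. Hence they are self-adjoint and
\begin{equation}\label{eq:order}
\Pi_{R/2}\leq T\leq\Pi_{4R},\qquad\vPi_{R/2}\leq\vT\leq\vPi_{4R}.
\end{equation}
In particular, each fixes the range of the smaller projection and maps into the range of the larger one. They also contract the supremum norm and commute with multiplication by $\cF_{R/2}$-measurable functions. The next lemma is proved in Appendix~\ref{app:loc}.

\begin{lemma}\label{lem:loc}
There is a linear operator $\cC$ from functions to vector fields with the following properties.
\begin{enumerate}
\item[(i)] For $\psi\in\mathscr S$, $T\psi$ is Lipschitz, $T\psi$ and $\cC\psi$ are $p$-smooth, and
\[
\nabla_pT\psi=\vT\nabla_p\psi,\qquad\nabla_xT\psi=\vT\nabla_x\psi+\cC\psi .
\]
\item[(ii)] $\cC=(\vPi_{4R}-\vPi_{R/4})\,\cC\,(\Pi_{4R}-\Pi_{R/4})$ and $\|\cC\psi\|\leq CR^{-1}\|\psi\|$.
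\item[(iii)] $|\cC\psi|\leq C(1+n_{4R})\|\psi\|_\infty$ and $|\cC^*\xi|\leq C(R^d+n_{4R})\|\xi\|_\infty$.
\end{enumerate}
\end{lemma}

The operator $\vT$ is self-adjoint and acts in the same way on position and momentum components. So \eqref{eq:form} gives, for $\phi,\psi\in\mathscr S$,
\begin{equation}\label{eq:pairing}
\langle\cL\phi,T\psi\rangle=-\cB(\nabla\phi,\vT\nabla\psi)-\langle\nabla_p\phi,\cC\psi\rangle,\qquad
\langle\cL T\phi,\psi\rangle=-\cB(\nabla\phi,\vT\nabla\psi)+\langle\cC\phi,\nabla_p\psi\rangle .
\end{equation}
Subtracting, we obtain the commutation relation
\begin{equation}\label{eq:commute}
\cL T\phi=T\cL\phi+\cC^*\nabla_p\phi+\nabla_p^*\cC\phi .
\end{equation}
No position derivative of $\phi$ appears in the two error terms.

\subsection{Decay of the Dependence on Distant Particles}

Fix $\tau>0$. For a time dependent function or field, write $\|\psi\|_\tau^2=\tau^{-1}\int_0^\tau\|\psi_t\|^2dt$. With $w$ as in Lemma~\ref{lem:hypo} and $r\leq L/4$ dyadic, set
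\[
\mathsf E(r)=\|(\Id-\vPi_r)\nabla w\|_\tau^2,\qquad\mathsf E_p(r)=\|(\Id-\vPi_r)\nabla_pw\|_\tau^2,\qquad
\mathsf S(r)=\!\!\sum_{r\leq r'\leq L/8\text{ dyadic}}\!\!\frac{\|(\Pi_{2r'}-\Pi_{r'})w\|_\tau^2}{r'^2}.
\]
The function $\mathsf F=\mathsf E+\mathsf S$ is nonincreasing, and it is bounded by $C$ in view of \eqref{eq:hardy2} and \eqref{eq:w}.

\begin{lemma}\label{lem:decay}
There is $a_0\in(0,1/2]$ such that $\mathsf F(r)\leq Cr^{-2a_0}$ for all dyadic $r\leq L/4$, uniformly in $\tau$.
\end{lemma}

\begin{proof}
We use Widman's hole-filling argument \cite{Widman}. Let $16\leq R\leq L/16$ be dyadic and set $\delta(R)=\mathsf F(R/4)-\mathsf F(4R)$. By Lemma~\ref{lem:loc}(ii),
\begin{equation}\label{eq:annulus}
\|\cC w\|_\tau^2+\|(\vPi_{4R}-\vPi_{R/4})\nabla w\|_\tau^2\leq C\delta(R).
\end{equation}

\emph{Momentum derivatives.} We test $\partial_tw=\cL w+\varphi$ against $(\Id-T)w$. The source term drops out because $T\varphi=\varphi$. In \eqref{eq:pairing}, the antisymmetric part of $\cB$ cancels, and we find
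\[
\frac12\frac d{dt}\langle w,(\Id-T)w\rangle=-\gamma\langle\nabla_pw,(\Id-\vT)\nabla_pw\rangle+\langle\nabla_pw,\cC w\rangle .
\]
The quantity $\langle w,(\Id-T)w\rangle$ is nonnegative and vanishes at $t=0$. In the last term we may replace $\nabla_pw$ by $(\vPi_{4R}-\vPi_{R/4})\nabla_pw$. Integrating in time and using \eqref{eq:order} and \eqref{eq:annulus} gives
\begin{equation}\label{eq:step1}
\mathsf E_p(4R)\leq C\delta(R).
\end{equation}

\emph{Position derivatives.} The field $\xi=\nabla w$ solves $\partial_t\xi=\cL\xi+\sA\xi+\nabla\varphi$. Let $\chi_j\in[0,1]$ be a smooth function of $x_j-x_0$, equal to $1$ when $|x_j-x_0|\leq R/4$ and to $0$ when $|x_j-x_0|\geq R/2$, with $|\nabla\chi_j|\leq C/R$. Define $(\sP\xi)_j=\chi_jT\xi_j$. This operator is self-adjoint, commutes with $\sG$, and satisfies $\vPi_{R/4}\leq\sP\leq\vPi_{4R}$. Since $(\Id-\sP)\nabla\varphi=0$,
\begin{equation}\label{eq:twistloc}
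\frac12\frac d{dt}\langle\sG(\Id-\sP)\xi,\xi\rangle=\langle\sG(\Id-\sP)\xi,\cL\xi\rangle+\langle\sG(\Id-\sP)\xi,\sA\xi\rangle .
\end{equation}
For a scalar $\psi\in\mathscr S$, \eqref{eq:form} and Lemma~\ref{lem:loc} give
\[
\langle\cL\psi,\psi-\chi_jT\psi\rangle=-\gamma\langle\nabla_p\psi,(\Id-\chi_j\vT)\nabla_p\psi\rangle+\langle\nabla_p\psi,\chi_j\cC\psi+(T\psi)\nabla_x\chi_j\rangle\leq\frac CR\|\nabla_p\psi\|\,\|\psi\| .
\]
We apply this to each component of $\sG^{1/2}\xi_j$ and sum over the components and over $j$. The first term on the right hand side of \eqref{eq:twistloc} is thus at most $CR^{-1}\|\nabla_p\xi\|\,\|\xi\|$.

For the second term, set $\xi'_p=(\Id-\vPi_{R/8})\xi_p$. The interaction has range $1$, so both $\vPi_{R/8}\xi_p$ and $\nabla^2H\,\vPi_{R/8}\xi_p$ lie in the range of $\vPi_{R/4}$, on which $\Id-\sP$ vanishes. Hence $\xi_p$ can be replaced by $\xi_p'$ in all terms except the one that is quadratic in $\xi_x$. We obtain
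\[
\langle\sG(\Id-\sP)\xi,\sA\xi\rangle\leq-\langle\xi_x,(\Id-\sP)\xi_x\rangle+C\|(\Id-\sP)\xi\|\,\|\xi_p'\|\leq-\frac12\langle\xi,(\Id-\sP)\xi\rangle+C\|\xi_p'\|^2 ,
\]
where we used $(\Id-\sP)^2\leq\Id-\sP\leq\Id-\vPi_{R/8}$. The quadratic form differentiated in \eqref{eq:twistloc} is nonnegative and vanishes at $t=0$. Integrating in time and using \eqref{eq:w} gives
\begin{equation}\label{eq:step2}
\mathsf E(4R)\leq C\,\mathsf E_p(R/8)+C/R .
\end{equation}

\emph{The function itself.} For $r'\geq4R$ we have $(\Pi_{2r'}-\Pi_{r'})Tw=0$. We apply \eqref{eq:hardy2} to $w-Tw$, whose gradient is $(\Id-\vT)\nabla w-(\cC w,0)$. With \eqref{eq:annulus}, this gives
\begin{equation}\label{eq:step3}
\mathsf S(4R)\leq C\big(\mathsf E(R/4)+\delta(R)\big)\leq C\big(\mathsf E(4R)+\delta(R)\big).
\end{equation}

For $R\geq2^9$, we combine \eqref{eq:step2} and \eqref{eq:step3} with \eqref{eq:step1} at scale $R/32$:
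\[
\mathsf F(4R)\leq C\big(\mathsf F(R/128)-\mathsf F(4R)\big)+C/R .
\]
Thus $\mathsf F(4R)\leq\frac C{C+1}\mathsf F(R/128)+1/R$, and the claim follows by iteration.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

Set $\tau=R^4$ and $u=\tau^{-1}\int_0^\tau w_t\,dt$. Then $\varphi+\cL u=w_\tau/\tau$. By \eqref{eq:w},
\[
\|\nabla u\|\leq C,\qquad\|u\|_\infty+\|\nabla u\|_\infty\leq CR^4,\qquad\|w_\tau/\tau\|\leq CR^{-2},\qquad\|w_\tau/\tau\|_\infty\leq C .
\]
If $L<16R$, every function is $\cF_{8\sqrt dR}$-measurable, and we take $g=u$, $V=w_\tau/\tau$ and $\zeta=0$.

Suppose now that $L\geq16R$. By \eqref{eq:commute}, the identity \eqref{eq:decomposition} holds for the $\cF_{4R}$-measurable triple
\[
g_0=Tu,\qquad V_0=Tw_\tau/\tau+\cC^*\nabla_pu,\qquad\zeta_0=\cC u .
\]
Lemmas~\ref{lem:loc}(ii) and~\ref{lem:decay} and Jensen's inequality in time give
\[
R\|\cC^*\nabla_pu\|+\|\cC u\|\leq C\,\mathsf F(R/4)^{1/2}\leq CR^{-a_0}.
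\]
So the required $L^2$ bounds hold. By Lemma~\ref{lem:loc}(iii), the uniform bounds hold wherever $n_{4R}\leq2R^{d+1}$. It remains to cut off the crowded configurations.

Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
\chi(x)=\int_\T\kappa(y-x_0)\,\theta\Big(R^{-d-1}\sum_{j\geq1}\theta\big(|x_j-y|/R-4\big)\Big)dy .
\]
This function is smooth and $\cF_{7R}$-measurable. It vanishes when $n_{4R}>2R^{d+1}$ and equals $1$ when $n_{7R}\leq R^{d+1}$. Since $(\theta')^2\leq C\theta$, we also have $|\nabla\chi|\leq C$. As $\chi$ does not depend on $p$,
\[
\cL(\chi g_0)=\chi\cL g_0+g_0\,p\cdot\nabla\chi=\chi\cL g_0+\nabla_pg_0\cdot\nabla\chi+\nabla_p^*(g_0\nabla\chi).
\]
Hence \eqref{eq:decomposition} holds with
\[
g=\chi g_0,\qquad V=\chi V_0+(1-\chi)\varphi+\nabla_pg_0\cdot\nabla\chi,\qquad\zeta=\chi\zeta_0+g_0\nabla\chi ,
\]
and the uniform bounds now hold everywhere. The new terms are bounded by $CR^4$ and vanish unless $n_{7R}>R^{d+1}$. Given all the others, each particle lies within distance $7R$ of $x_0$ with probability at most $CR^d/L^d$. Therefore $\nu(e^{n_{7R}})\leq e^{CR^d}$ and $\nu(n_{7R}>R^{d+1})\leq Ce^{-R}$, so the $L^2$ bounds are preserved. Finally, integrating \eqref{eq:decomposition} against $\nu$ shows that $V$ is centered. \qed

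\section{Proofs of Theorems~\ref{thm:response}, \ref{thm:estimators} and \ref{thm:einstein}}\label{sec:proofs}

Let $g,V,\zeta$ be given by Proposition~\ref{prop:local} at scale $R$, and set $\alpha_R=\nu(F\cdot\nabla_pg)$. Note that $|\alpha_R|\leq C$.

\begin{lemma}\label{lem:main}
There is $R_0\leq C$ such that, if $R\geq R_0$ is dyadic and $\max(|\eta|,t^{-1/2})\leq R^{-d-9}$, then
\[
\E_\eta\Big|\int_0^t\varphi(z_s)\,ds-M_t^g-\eta t\alpha_R\Big|^2\leq CR^{-2a_0}(\eta^2t^2+t),\qquad\E_\eta|M^g_t|^2\leq Ct .
\]
\end{lemma}

\begin{proof}
Set $\varepsilon=R^{-a_0}$, $\delta=\max(|\eta|,t^{-1/2})$ and $V_\eta=V+\eta(F\cdot\nabla_pg-\alpha_R)$. The function $V_\eta$ is centered and $R\|V_\eta\|\leq C\varepsilon$. By It\^o's formula and \eqref{eq:decomposition},
\[
\int_0^t\varphi(z_s)\,ds-M^g_t-\eta t\alpha_R=Y+g(z_0)-g(z_t),\qquad Y=\int_0^t(V_\eta+\nabla_p^*\zeta)(z_s)\,ds ,
\]
where in this formula $z_0$ denotes the initial state. The boundary terms are at most $CR^{d+5}\leq C\varepsilon\sqrt t$.

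Let $\lambda=\pm\delta/\varepsilon$, so that $|\lambda|\leq R^{-d-8}$. If $R_0$ is large enough, \eqref{eq:bernstein} applies with $r=8\sqrt dR$ to the functions $4\lambda V_\eta$ and $64\lambda^2|\zeta|^2/\gamma$. By \eqref{eq:LZ} for $8\lambda\zeta$ and the Cauchy--Schwarz inequality,
\[
\E_0\exp\Big(4\lambda\int_0^t\nabla_p^*\zeta\Big)\leq\Big(\E_0\exp\Big(\frac{64\lambda^2}\gamma\int_0^t|\zeta|^2\Big)\Big)^{1/2}\leq e^{Ct\lambda^2\varepsilon^2},\qquad
\E_0\exp\Big(4\lambda\int_0^tV_\eta\Big)\leq e^{Ct\lambda^2\varepsilon^2}.
\]
Hence $\log\E_0e^{2\lambda Y}\leq Ct\delta^2$, and \eqref{eq:girsanov} gives $\log\E_\eta e^{\lambda Y}\leq Ct\delta^2$. The function $\log^2$ is concave on $[e,\infty)$ and $t\delta^2\geq1$, so
\[
\lambda^2\,\E_\eta Y^2\leq\big(1+\log\E_\eta e^{|\lambda Y|}\big)^2\leq Ct^2\delta^4 .
\]
This is the first bound. For the second, we apply Jensen's inequality, \eqref{eq:girsanov} and \eqref{eq:bernstein} to $\delta^2|\nabla_pg|^2$. This gives $\delta^2\,\E_\eta\int_0^t|\nabla_pg|^2ds\leq Ct\delta^2$, and we conclude by It\^o's isometry.
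\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:response} and \ref{thm:estimators}]
Divide by $(\eta t)^2$ in Lemma~\ref{lem:main} and let $t\to\infty$. We obtain
\begin{equation}\label{eq:quotient}
\Big|\frac{\nu_\eta(\varphi)}\eta-\alpha_R\Big|\leq CR^{-a_0}\qquad\text{for }0<|\eta|\leq R^{-d-9}.
\end{equation}
As $R$ is arbitrary, the limit $\alpha$ exists. Moreover $|\alpha-\alpha_R|\leq CR^{-a_0}$, so $|\alpha|\leq C$.

Set $a=a_0/(2d+18)$. Given $\eta$, let $R$ be the largest dyadic number not exceeding $|\eta|^{-1/(2d+18)}$. If $R\geq R_0$, Lemma~\ref{lem:main} applies for all $t\geq1/|\eta|$, and $R^{-a_0}\leq C|\eta|^a$. Theorem~\ref{thm:response} then follows from \eqref{eq:quotient}, and Theorem~\ref{thm:estimators} from the two bounds of the lemma. If $R<R_0$, then $|\eta|\geq c$ and all the bounds are trivial, with $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:einstein}]
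We take $\varphi=e\cdot\nabla_{x_0}H$, which satisfies Assumption~\ref{ass:local} up to a factor $C$. Write $\beta_t=\sqrt{2\gamma}\,e\cdot W_{0,t}$, where $W_0$ is the noise acting on the tagged particle, and $\Delta_t=e\cdot(p_{0,t}-p_{0,0})$. The equation for $p_0$ reads
\begin{equation}\label{eq:balance}
\gamma X_t=\eta t+\beta_t-\int_0^t\varphi(z_s)\,ds-\Delta_t .
\end{equation}
Since the force on the tagged particle is bounded, $\E_\eta\Delta_t^2\leq C$ and $\gamma v(\eta)=\eta-\nu_\eta(\varphi)$. Set $D=(1-\alpha)/\gamma$. With this definition, the two bounds involving $\eta$ follow from \eqref{eq:balance} and Theorems~\ref{thm:response} and~\ref{thm:estimators}.

\emph{Identification of $D$.} Let $\eta=0$. The law of the stationary path is invariant under time reversal combined with $p\mapsto-p$. This transformation changes the sign of $X_t$ and preserves $\Delta_t$ and $\int_0^t\varphi$. So $X_t$ is orthogonal to these two variables, and \eqref{eq:balance} gives $\gamma^2\E_0[X_t^2]=\E_0[\gamma X_t\beta_t]$.

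Let $R$ be the largest dyadic number not exceeding $t^{1/(2d+18)}$. We may assume $R\geq R_0$, since otherwise $t\leq C$ and $\E_0[X_t^2]\leq t^2$. By Lemma~\ref{lem:main}, $\gamma X_t$ equals $\beta_t-M_t^g$ up to an error of order $R^{-a_0}\sqrt t$ in $L^2$. Therefore
\[
\gamma^2\E_0[X_t^2]=\E_0\big[(\beta_t-M_t^g)\beta_t\big]+O(R^{-a_0}t)=2\gamma t(1-\alpha_R)+O(R^{-a_0}t)=2\gamma^2tD+O(t^{1-a}).
\]

\emph{Positivity of $D$.} Let $G=e\cdot(\gamma x_0+p_0)$, with $x_0$ lifted to $\R^d$. Then $\cL G=-\varphi$, so $P_tG=G-w_t$. Its gradient $\xi_t$ solves $\partial_t\xi=\cL\xi+\sA\xi$. By \eqref{eq:twist},
\[
\int_0^t\|\xi_s\|^2ds\leq C+\gamma\Lambda\int_0^t\|(\xi_s)_p\|^2ds .
\]
Let $U_0$ be the insertion energy of the tagged particle. Under $e^{U_0}\nu$, the position $x_0$ is uniform and independent of the other variables. Thus $\nu(e^{U_0}\nabla_{x_0}w_s)=0$, which gives $\nu\big(e^{U_0}\,e\cdot(\xi_s)_{x_0}\big)=\gamma\nu(e^{U_0})$ and $\|\xi_s\|\geq\gamma e^{-2U_\star}$. On the other hand, the mean conditional variance of $G(z_t)$ given the initial state is $2\gamma\int_0^t\|(\xi_s)_p\|^2ds$. It is at most $\E_0(\gamma X_t+\Delta_t)^2$. Dividing by $t$ and letting $t\to\infty$ yields $D\geq c$.
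\end{proof}

\section{Perspectives}\label{sec:perspectives}

The exponent $a$ comes from hole-filling and is not optimal. In $d\geq3$ we expect a remainder of order $\eta^2$ in Theorem~\ref{thm:response}, which would require sharp decay rates in Lemma~\ref{lem:decay}. The function $g$ in Theorem~\ref{thm:estimators} is given by an explicit formula, but it is not cheap to evaluate. The theorem says that a good control variate can be sought among functions of a neighborhood whose size is independent of $N$. Any numerical approximation of $g$ leaves the mean of the estimator unchanged.

The structure of the Gibbs measure enters mainly through Proposition~\ref{prop:hardy} and the conditional variance bound \eqref{eq:forcevar}. It would be interesting to prove these under a general spatial mixing condition. Uncapped Lennard-Jones interactions, which have neither a bounded insertion energy nor a bounded Hessian, remain outside our analysis. So do two-dimensional fluids, where the Hardy inequality fails, and forcings that act on all particles, for which the entropy production grows with $N$.

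\appendix

\section{Proof of Proposition~\ref{prop:hardy}}\label{app:hardy}

\paragraph{Conditional Gibbs measures.} Let $\Omega$ be either $\T$ or the complement of a ball of radius at most $L/4$, so that $|\Omega|\geq L^d/2$. We condition on $z_0$, on the set $O$ of labels of the untagged particles in $\Omega$, and on the states of the remaining particles. Denote by $\pi$ the resulting law of $(z_j)_{j\in O}$. We write $\sz=(y,v)$ for a one-particle state and $d\sz=dy\,\mathcal N(dv)$, where $\mathcal N$ is the standard Gaussian measure. Let $x^{(j)}$ be the configuration without particle $j$. Given the others, particle $j\in O$ has the following density with respect to $d\sz$ on $\Omega\times\R^d$:
\[
q_j(y)=e^{-U(y|x^{(j)})}\Big/\int_\Omega e^{-U(y'|x^{(j)})}dy' .
\]
We use this formula for all $y\in\T$, and note that $cL^{-d}\leq q_j\leq CL^{-d}$.

Adding or removing a particle at $y'$ changes $e^{-U(y|\cdot)}$ by at most $(e^{U_\star}-e^{-U_\star})\one_{\{|y-y'|<1\}}$. So moving one particle from $y'$ to $y''$ changes $q_j(y)$ by at most
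\begin{equation}\label{eq:sensitivity}
c_\star L^{-d}\big(\mathsf k(y,y')+\mathsf k(y,y'')\big),\qquad\mathsf k(y,y')=\one_{\{|y-y'|<1\}}+L^{-d},\qquad c_\star=C_d(e^{4U_\star}-1),
\end{equation}
where $C_d$ denotes constants depending only on $d$. Let $\cK$ be the integral operator on $\T$ with kernel $\rho c_\star\mathsf k$. For $1\leq r\leq L$, set $m_r(y)=(1+|y|/r)^{-5/2}$. Since $5/2<d$, we have $L^{-d}\int m_r\leq C_d\min m_r$, and hence $\int\mathsf k(y,y')m_r(y)\,dy\leq C_dm_r(y')$. We fix $c_d$ in Assumption~\ref{ass:density} so small that $\cK$ has norm at most $1/2$ on $L^\infty$, on $L^1$ and on each $L^1(m_r\,dy)$. The same then holds on $L^2(m_r\,dy)$.

We use the following result of Wu \cite[Theorem 2.1]{Wu}. For a probability measure on a finite product space, let $c_{jk}$ be the largest total variation distance between the conditional laws of coordinate $j$ given two configurations that differ only in coordinate $k$. If $\max_j\sum_kc_{jk}\leq1/2$, then the variance of any function is at most twice the sum of its mean conditional variances in each coordinate. By \eqref{eq:sensitivity} this condition holds for $\pi$, so
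\begin{equation}\label{eq:wu}
\Var_\pi(G)\leq2\sum_{j\in O}\pi(\Var_jG).
\end{equation}

We also need a version of Dobrushin's comparison estimate \cite{Dobrushin} which keeps track of positions.

\begin{lemma}\label{lem:compare}
Let $\pi'$ have a bounded positive density with respect to $\pi$, and let $q_j'(\sz)$ be its one-particle conditional densities. Set $\Delta(y)=\one_\Omega(y)\sum_{j\in O}\pi'\big[\int|q_j'(y,v)-q_j(y)|\,\mathcal N(dv)\big]$. Let $f\geq0$ be bounded. Suppose that changing the state of one particle, with old and new positions $y'$ and $y''$, changes $G$ by at most $f(y')+f(y'')$. Then
\[
|\pi'(G)-\pi(G)|\leq\int f\,(\Id-\cK)^{-1}\Delta\,dy .
\]
\end{lemma}

\begin{proof}
Run the stationary Gibbs samplers $Z$ and $Z'$ of $\pi$ and $\pi'$. Each label is updated at rate one, simultaneously in both copies and with a maximal coupling. Let $\mu_t=\sum_j\E[\one_{\{Z_j\neq Z_j'\}}(\delta_{x_j}+\delta_{x_j'})]$ at time $t$. Just after an update of $j$, the contribution of $j$ to $\mu_t$ has density $\int|q_j'(y,v|Z')-q_j(y|Z)|\,\mathcal N(dv)$. Inserting $q_j(y|Z')$ and using \eqref{eq:sensitivity}, we get $\partial_t\mu_t\leq-\mu_t+\Delta+\cK\mu_t$. Hence
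\[
\mu_t\leq e^{-t(\Id-\cK)}\mu_0+(\Id-\cK)^{-1}\Delta ,
\]
and the mass of the first term tends to zero. Since $|\pi'(G)-\pi(G)|\leq\int f\,d\mu_t$ for all $t$, the claim follows.
\end{proof}

\paragraph{One-particle estimate.} By translation invariance we may fix $x_0=0$. Let $h^{j,\sz}$ denote $h$ with particle $j$ moved to $\sz$, and let $\bar h_j=L^{-d}\int h^{j,\sz}d\sz$. Define
\[
\mathsf e(y)=L^{-d}\sum_{j\geq1}\nu\Big[\int(h^{j,(y,v)}-\bar h_j)^2\,\mathcal N(dv)\Big].
\]
The Hardy inequality of $\R^d$, a cutoff at scale $L$, and the Poincar\'e inequalities of $\T$ and $\mathcal N$ give
\[
\int(1+|y|)^{-2}(h^{j,\sz}-\bar h_j)^2d\sz\leq C\int|\nabla_\sz h^{j,\sz}|^2d\sz .
\]
As $L^{-d}\leq Cq_j$ for $\Omega=\T$, we deduce that
\begin{equation}\label{eq:onebody}
\int(1+|y|)^{-2}\mathsf e(y)\,dy\leq C\|\nabla h\|^2 .
\end{equation}
Similarly, $q_j\leq CL^{-d}$ gives $\sum_j\|h-\bar h_j\|^2\leq C\int\mathsf e$.

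If $G\geq0$ and $\|G\|=1$, then $\|G-1\|^2\leq2\Var_\nu(G)$. We apply \eqref{eq:wu} with $\Omega=\T$ and the Gaussian Poincar\'e inequality in the independent variable $p_0$. For $G=h$ this gives
\[
\|h-1\|^2\leq C\int\mathsf e+C\|\nabla h\|^2\leq CL^2\|\nabla h\|^2 .
\]

\paragraph{The marginal on a ball.} Let $1\leq r\leq L/4$ and $B=\{|y|<r\}$. From now on $\Omega=\T\setminus B$. The value of $h_r$ does not depend on the state of a particle as long as that particle stays in $\Omega$. We use this value as the constant in the bound on $\Var_jh_r$. Since also $\|\nabla_{p_0}h_r\|\leq\|\nabla_{p_0}h\|$, the preceding argument gives
\begin{equation}\label{eq:hr}
\|h_r-1\|^2\leq C\|\nabla h\|^2+C\mathsf D,\qquad\mathsf D=\nu\Big[\sum_{j\in O}\int_{B\times\R^d}(h_r^{j,\sz}-h_r)^2\,\pi\big(q_j(y)\big)\,d\sz\Big].
\end{equation}
Here we used the identity $\nu[\one_{\{x_j\in B\}}G]=\nu[\one_{\{j\in O\}}\int_{B\times\R^d}G^{j,\sz}q_j(y)\,d\sz]$, valid for any bounded $G$.

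For $j\in O$ and $y\in B$, placing particle $j$ at $\sz$ reweights the law of the other outer particles by $q_j=q_j(y)$. Thus $(h_r^{j,\sz})^2=\pi[(h^{j,\sz})^2q_j]/\pi[q_j]$. Let $\pi'=h^2\pi/h_r^2$. We insert the intermediate value $(\pi[h^2q_j]/\pi[q_j])^{1/2}$ and use the triangle inequality in $L^2(q_j\pi)$ to get
\[
(h_r^{j,\sz}-h_r)^2\leq2\,\frac{\pi[(h^{j,\sz}-h)^2q_j]}{\pi[q_j]}+2h_r^2\Big(\frac{\pi'[q_j]}{\pi[q_j]}-1\Big)^2 .
\]
The first term contributes to $\mathsf D$ at most $C\int_B\mathsf e+C(r/L)^d\int\mathsf e\leq C\int m_r\mathsf e$.

For the second term, let $\mathcal M=c_\star\mathsf k(\Id-\cK)^{-1}$, a positive operator which is bounded on $L^1(m_r\,dy)$ and $L^2(m_r\,dy)$. By Lemma~\ref{lem:compare}, \eqref{eq:sensitivity} and the bounds on $q_j$,
\[
\Big|\frac{\pi'[q_j]}{\pi[q_j]}-1\Big|\leq C\min\big(1,\mathcal M\Delta(y)\big).
\]
To estimate $\Delta$, set $\hat h_j^2=\int_{\Omega\times\R^d}(h^{j,\sz})^2q_j\,d\sz$. Then $q_j'=q_j(h^{j,\sz})^2/\hat h_j^2$ and $\pi[\hat h_j^2]=h_r^2$. Hence, for $y\in\Omega$,
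\[
\Delta(y)=h_r^{-2}\sum_{j\in O}\pi\Big[\int q_j\big|(h^{j,\sz})^2-\hat h_j^2\big|\,\mathcal N(dv)\Big]\leq C\sqrt{\mathsf d(y)}+\mathsf d(y),
\]
where
\[
\mathsf d(y)=h_r^{-2}\sum_{j\in O}\pi\Big[\int q_j(h^{j,\sz}-\hat h_j)^2\,\mathcal N(dv)\Big].
\]
In the last step we used $|s^2-s'^2|\leq2s'|s-s'|+|s-s'|^2$ for $s,s'\geq0$, and the Cauchy--Schwarz inequality. Since $\min(1,s+s')^2\leq2s^2+2s'$,
\[
\int_B\min(1,\mathcal M\Delta)^2\leq C\int m_r\big((\mathcal M\sqrt{\mathsf d})^2+\mathcal M\mathsf d\big)\leq C\int m_r\mathsf d .
\]
By the triangle inequality, $(\hat h_j-\bar h_j)^2\leq\int_{\Omega\times\R^d}(h^{j,\sz}-\bar h_j)^2q_j\,d\sz$. Therefore $\nu[h_r^2\mathsf d(y)]\leq C\mathsf e(y)+CL^{-d}\int\mathsf e$. As $\sum_j\pi[q_j]\leq C$, the second term also contributes at most $C\int m_r\mathsf e$ to $\mathsf D$.

We have shown that $\|h_r-1\|^2\leq C\|\nabla h\|^2+C\int m_r\mathsf e$. Finally, $\sum_{r\text{ dyadic}}r^{-2}m_r(y)\leq C(1+|y|)^{-2}$ because $5/2>2$. The proposition now follows from \eqref{eq:onebody}. \qed

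\section{Proof of Lemma~\ref{lem:loc}}\label{app:loc}

\paragraph{The operator $\cC$.} Fix $y$ with $|y-x_0|<R/2$ and set $r_j=|x_j-y|$. For a given set $S$, $E_{y,r}\psi$ is a ratio of two integrals over the outer particles. It is continuous in $r$ and, for $\psi\in\mathscr S$, smooth in $(z_j)_{j\in S}$. For $j\in S$,
\[
\nabla_{p_j}E_{y,r}\psi=E_{y,r}\nabla_{p_j}\psi,\qquad\nabla_{x_j}E_{y,r}\psi=E_{y,r}\nabla_{x_j}\psi-\Cov_{y,r}(\psi,\nabla_{x_j}H),
\]
where $\Cov_{y,r}$ is the conditional covariance. This covariance vanishes unless $r-1\leq r_j<r$. In particular it vanishes for $j=0$.

As $r$ increases, $E_{y,r}\psi$ is a martingale which jumps only at the radii $r_j$. Denote its jumps by $J_j$. The integral $\int_R^{2R}E_{y,r}\psi\,dr$ is a finite sum of integrals whose endpoints are among $R$, $2R$ and the $r_j$. It is therefore Lipschitz, and differentiating the endpoint $r_j$ produces $-J_j$. This proves (i), with $\cC=\cC^1+\cC^2+\cC^3$, where for $j\geq1$
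\begin{align*}
(\cC^1\psi)_0&=-\frac1R\int_R^{2R}\!\!\int\nabla\kappa(y-x_0)\,E_{y,r}\psi\,dy\,dr,\\
(\cC^2\psi)_j&=-\frac1R\int_R^{2R}\!\!\int\kappa(y-x_0)\,\one_{\{j\in S\}}\Cov_{y,r}(\psi,\nabla_{x_j}H)\,dy\,dr,\\
(\cC^3\psi)_j&=-\frac1R\int\kappa(y-x_0)\,\one_{\{R<r_j<2R\}}\frac{x_j-y}{r_j}\,J_j\,dy ,
\end{align*}
and all other components are zero. These formulas make sense for any bounded measurable $\psi$.

\paragraph{Proof of (ii).} The formulas involve only particles within distance $4R$ of $x_0$, so $\cC=\vPi_{4R}\,\cC\,\Pi_{4R}$. If $\psi$ is $\cF_{R/4}$-measurable, then $E_{y,r}\psi=\psi$, and $\cC\psi=0$ because $\int\nabla\kappa=0$. For general $\psi$, the components $j\geq1$ vanish when $|x_j-x_0|<R/4$. Moreover $\Pi_{R/4}(\cC^1\psi)_0=-\Pi_{R/4}\psi\int\nabla\kappa=0$. This proves the identity in (ii).

We turn to the $L^2$ bound, working conditionally on $x_0$. For $\cC^1$ it follows from Jensen's inequality and $\int|\nabla\kappa|\leq C/R$. For $\cC^3$ it follows from Jensen's inequality and the martingale bound $\nu(\sum_jJ_j^2)\leq\|\psi\|^2$.

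For $\cC^2$, let $(\xi_j)_{j\in S}$ be a unit vector and $G=\sum_{j\in S}\xi_j\cdot\nabla_{x_j}H$. Removing an outer particle $k$ changes $G$ by $\sum_j\xi_j\cdot\nabla_{x_j}U(x_k|x^{(k)})$. The square of this quantity is at most $C\sum_{j:|x_j-x_k|\leq1}|\xi_j|^2$. Integrating over $x_k$ gives $\Var_kG\leq CL^{-d}$. By \eqref{eq:wu}, the conditional variance of $G$ satisfies
\begin{equation}\label{eq:forcevar}
\Var_{y,r}(G)\leq C .
\end{equation}
Since $G$ depends only on the particles in $S(y,r+1)$, duality gives
\[
\sum_{j\in S}|\Cov_{y,r}(\psi,\nabla_{x_j}H)|^2\leq C\,\Var_{y,r}(E_{y,r+1}\psi).
\]
The mean of the right hand side is $C(\|E_{y,r+1}\psi\|^2-\|E_{y,r}\psi\|^2)$, whose integral over $r\in[R,2R]$ is at most $C\|\psi\|^2$. For each $j$ and $y$, only an interval of radii of length at most one contributes to $(\cC^2\psi)_j$. The Cauchy--Schwarz inequality therefore yields $\|\cC^2\psi\|^2\leq CR^{-2}\|\psi\|^2$.

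\paragraph{Proof of (iii).} Each component of $\cC\psi$ is bounded by $C\|\psi\|_\infty$, and at most $1+n_{4R}$ components are nonzero. This gives the first bound. The second follows by duality from
\[
\nu(|\cC\psi|)\leq C\,\nu\big((R^d+n_{4R})|\psi|\big),
\]
which we now prove. It is immediate for $\cC^1$. For $\cC^2$, we use $\sum_{j\in S}|\Cov_{y,r}(\psi,\nabla_{x_j}H)|\leq CE_{y,r}(n_{4R}|\psi|)$.

For $\cC^3$, we write $|J_j|\leq E_{y,r_j+}|\psi|+E_{y,r_j-}|\psi|$ and sum over the labels with $R<r_j<2R$. By optional sampling, the terms at $r_j+$ contribute at most $\nu(n_{4R}|\psi|)$. Given the particles within distance $r$ of $y$, each outer particle has conditional density at most $CL^{-d}$. So the jumps occur at total rate at most $Cr^{d-1}$, and the terms at $r_j-$ contribute at most $CR^d\nu(|\psi|)$. \qed

\end{document}
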